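\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\am}{am}

\begin{document}

\title[Scaling law in the Standard Map at complex parameters.]
{Scaling law in the Standard Map at complex parameters.
Analytic continuation of the Lindstedt series.}
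\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Carletti and Laskar showed that the critical function of the standard map
scales linearly at the fundamental resonance, and asked for the shape of the
domain of analyticity of the invariant curves in the complex parameter
$\epsilon$. We find the limit shape as the rotation number $\omega$ tends to
zero under a mild Diophantine condition.

The Lindstedt series continues analytically to the slit disc
$|\epsilon|<\pi^2\omega$, $|\arg\epsilon|<\pi$, and on this scale it continues
across no part of the boundary. The linear law thus holds in the complex plane,
with the sharp constant $\pi^2$. We also obtain the asymptotics of the
analyticity strip and of the radius of convergence, and we show that the
continuation is not single--valued.
\end{abstract}

\maketitle

\section{Introduction.}

The orbits of the standard map
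$T_\epsilon(x,y)=(x+y+\epsilon\sin x,\,y+\epsilon\sin x)$
\cite{Chirikov} are the solutions of
\begin{equation}\label{eq:rec}
x_{n+1}-2x_n+x_{n-1}=\epsilon\sin x_n,\qquad y_n=x_n-x_{n-1}.
\end{equation}
By an \emph{invariant circle} we mean a homotopically non--trivial invariant
curve. By Birkhoff's theorem it is a Lipschitz graph \cite{Herman}, and its
rotation number is $\omega=\lim x_n/(2\pi n)$. The \emph{critical function}
$\epsilon_{crit}(\omega)$ is the supremum of the $\epsilon\geq0$ such that a
$\mathcal C^1$ invariant circle of rotation number $\omega$ exists for all
parameters in $[0,\epsilon]$. We write $\omega^+(\epsilon)$ for the infimum of
the positive rotation numbers of the $\mathcal C^1$ invariant circles of
$T_\epsilon$.

A parametrisation $x=\theta+u(\theta)$, with $u$ of period $2\pi$, conjugates
the dynamics to a rotation when
\begin{equation}\label{eq:hull}
u(\theta+2\pi\omega)-2u(\theta)+u(\theta-2\pi\omega)
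=\epsilon\sin(\theta+u(\theta)).
\end{equation}
For irrational $\omega$ there is a unique formal solution
$\sum_{n\geq1}\epsilon^nu_n(\theta)$ of zero mean, the \emph{Lindstedt series}.
Let $\rho_{crit}(\omega)$ be the infimum over $\theta$ of its radius of
convergence. When we continue its sum analytically in $\epsilon$, we regard it
as taking values in the continuous periodic functions of $\theta$. For such a
function, with Fourier coefficients $\hat u_k$,
\[
\sigma(u)=-\limsup_{|k|\to\infty}|k|^{-1}\ln|\hat u_k|\in[0,+\infty]
\]
is the half--width of the largest strip $|\Im\theta|<\sigma$ of analyticity.

The radius of convergence has been studied in detail. By the results of Davie
\cite{Davie} and of Berretti and Gentile \cite{BG2}, the sum of
$\ln\rho_{crit}$ and twice the Brjuno function is bounded. Hence
$\rho_{crit}$ is of order $\omega^2$ for well--behaved $\omega\to0$. When
$\omega$ is complex and tends to zero non--tangentially, the series in the
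variable $\epsilon/\omega^2$ tends to a solution of the pendulum equation, with
branch points on the imaginary axis \cite{BM,BG1}.

For real $\epsilon$ the scale is different. Carletti and Laskar \cite{CL},
building on Treschev and Zubelevich \cite{TZ} and on Gelfreich
\cite{Gelfreich}, obtained the linear law
\begin{equation}\label{eq:CL}
|\ln\omega^+(\epsilon)-\ln\epsilon|\leq c
\end{equation}
with an unspecified constant. They also state it for $\epsilon_{crit}$. In that
form it needs an arithmetic restriction on $\omega$; see \cite{BG3}, which
contains further numerical evidence. Comparing the two scales, they asked for
the geometry of the domain of analyticity in complex $\epsilon$. They suggested
that it is bounded by a thin ellipse, with semi--axes of order $\omega$ and
$\omega^2$, or by some more complicated curve. Berretti, Falcolini and Gentile
\cite{BFG} explored the domain with Pad\'e approximants, which detect mainly the
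singularities near the origin. De la Llave and Tompaidis \cite{LT} studied its
branch points for complex $\omega$. We know of no earlier theorem that
describes the domain on the scale $\omega$.

Fix $\tau\geq1$ and let $\gamma(\omega)=\inf_{k\geq1}k^\tau\dist(k\omega,\Z)$.
We call a sequence $\omega\to0^+$ \emph{admissible} if
\[
\sqrt\omega\,\ln\frac1{\gamma(\omega)}\to0 .
\]
An example is $\omega_n=1/\big(n+\frac{\sqrt5-1}2\big)$. So is any sequence
tending to zero in $\{\gamma(\omega)\geq\omega^2\}$, a set which for $\tau>1$
has density one at $0^+$. Put
\[
\epsilon=\omega w^2,\qquad
\D=\{w\in\C:\ |w|<\pi,\ \Re w>0\},\qquad
H(w)=\Re\Big(\frac{\pi^2}{w}-w\Big).
\]
The half--disc $\D$ corresponds to the slit disc $0<|\epsilon|<\pi^2\omega$,
$|\arg\epsilon|<\pi$. The harmonic function $H$ is positive in $\D$ and vanishes
on $\partial\D\setminus\{0\}$. Our main result is the following.

\begin{theorem}\label{the:main}
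Let $\omega\to0$ along an admissible sequence.
\begin{enumerate}
\item[(i)] Let $\mathcal C\subset\D$ be compact and convex, with
$1\in\mathcal C$. For small $\omega$ the sum of the Lindstedt series continues
analytically along $[0,\omega]$, and from there to a function $u^+$ on a
neighbourhood of $\{\omega w^2:w\in\mathcal C\}$.
\item[(ii)] The rescaled width
$S_\omega(w)=\omega^{-1/2}\sigma\big(u^+(\cdot,\omega w^2)\big)$ tends to $H$ in
$L^1_{loc}(\D)$, and $S_\omega\geq H-o(1)$ uniformly on compact sets.
\item[(iii)] Let $\Delta$ be an open disc not contained in $\D$, and let
$w_1\in\Delta\cap\D$. For small $\omega$ the germ of
$w\mapsto u^+(\cdot,\omega w^2)$ at $w_1$ has no analytic continuation to
$\Delta$.
\end{enumerate}
\end{theorem}

On the real axis we obtain the sharp form of \eqref{eq:CL}. The constant is the
one suggested by Chirikov's estimate of the stochastic layer \cite{Chirikov} and
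by the relation between that layer and the lobes \cite{Lazutkin,Treschev}.

\begin{theorem}\label{the:real}
As $\epsilon\to0^+$ we have $\omega^+(\epsilon)\sim\epsilon/\pi^2$. Moreover
$\limsup_{\omega\to0^+}\epsilon_{crit}(\omega)/\omega=\pi^2$, and
$\epsilon_{crit}(\omega)\sim\pi^2\omega$ along every admissible sequence.
\end{theorem}

The last theorem explains how the two scales fit together. Let
$\mathcal S(\omega)$ be the Mittag--Leffler star of the Lindstedt series, that
is, the set of $\epsilon$ to which it continues along the segment
$[0,\epsilon]$. The series is unchanged by
$(\theta,\epsilon)\mapsto(\theta+\pi,-\epsilon)$, so its continuation through
the negative axis is $u^-(\theta,\epsilon)=u^+(\theta+\pi,-\epsilon)$. Let
$\psi(y)=\sum_{n\geq0}y^{n(n+1)/2}$. Let $\Lambda=0.1076\ldots$ be Halphen's
constant, the smallest positive root of
$\sum_{n\geq0}(2n+1)^2(-\Lambda)^{n(n+1)/2}=0$, and put
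\[
c_*=16\pi^2\sqrt\Lambda\;\psi(-\Lambda)^4\approx32.67 .
\]

\begin{theorem}\label{the:star}
Let $\omega\to0$ along an admissible sequence.
\begin{enumerate}
\item[(i)] $\rho_{crit}(\omega)\sim c_*\omega^2$.
\item[(ii)] If $z\notin\R$ and $|z|<\pi^2$, then
$u^+(\cdot,\omega z)\neq u^-(\cdot,\omega z)$ for small $\omega$.
\item[(iii)] Let $\mathcal S_0=\{|z|<\pi^2,\ \Re z\neq0\}$. A compact subset of
$\mathcal S_0$ is contained in $\mathcal S(\omega)/\omega$ for small $\omega$.
An open disc not contained in $\mathcal S_0$ is, for small $\omega$, not
contained in $\mathcal S(\omega)/\omega$.
\end{enumerate}
\end{theorem}

Thus the star is asymptotically a round disc cut along its imaginary diameter.
Only the imaginary direction sees the quadratic law.

The proofs compare two exponentially small quantities. With $h=\sqrt\epsilon$,
the pendulum orbit of period $1/\omega$ has energy about $e^{-h/\omega}$ relative
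to the separatrix, while the map is integrable up to about $e^{-\pi^2/h}$. Their
ratio has modulus $\exp(H(w)/\sqrt\omega)$. To exploit this we construct an
approximate solution with the sharp exponent, by modifying the symbol of the
second difference. We then correct it by the Lagrangian KAM scheme of Levi and
Moser \cite{LM}, with corrections that are composed rather than added. In the
other direction we use Gelfreich's theorem to bound the strip at one real value
of $w$. Hartogs' subharmonicity argument spreads this bound over $\D$.

\section{Scaling law for complex parameters.}\label{sec:main}

In this section we prove Theorems~\ref{the:main} and~\ref{the:real}. We first
state three propositions and deduce the theorems from them.

Put $x(s)=2\pi s+u(2\pi s)$. Equation \eqref{eq:hull} becomes
\begin{equation}\label{eq:E}
\E(x)(s):=x(s+\omega)-2x(s)+x(s-\omega)-\epsilon\sin x(s)=0 .
\end{equation}
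Let $\Sigma_r=\{|\Im s|<r\}$, let $|\cdot|_r$ be the supremum norm on
$\Sigma_r$, and let $\av{f}=\int_0^1f\,ds$. We denote by $\X_r$ the set of odd
holomorphic functions on $\Sigma_r$ with $x(s+1)=x(s)+2\pi$. We write
$f\asymp g$ when $f/g$ lies between two positive constants.

We parametrise the rotations of the pendulum by the nome $Q$, $|Q|<1$. With the
usual notation $\mathrm k,\mathrm k',\mathrm K,\mathrm E$ for moduli and
complete integrals \cite[Ch.~21--22]{WW}, set
\begin{align*}
P(s,Q)&=\pi+2\am\big(2\mathrm K(s-\tfrac12)\big)
=2\pi s+4\sum_{n\geq1}\frac{(-Q)^n}{n(1+Q^{2n})}\sin2\pi ns,\\
F(Q)&=4\mathrm k^2\mathrm K^2=16\pi^2Q\,\psi(Q^2)^4 .
\end{align*}
Then $P''=F\sin P$. For $Q=e^{-\pi^2/\zeta}$ with $\Re\zeta>0$, Poisson
summation gives
\begin{equation}\label{eq:poisson}
P'(s)=2\zeta\sum_{n\in\Z}\sech\zeta(s-n-\tfrac12),\qquad
\sqrt F=\zeta\vartheta^2,\quad \vartheta=\sum_{n\in\Z}(-1)^ne^{-n^2\zeta}.
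\end{equation}
Fix $\varphi_0<\pi/2$. As $\zeta\to\infty$ in $|\arg\zeta|\leq\varphi_0$, both
$\sqrt F-\zeta$ and its derivative are exponentially small. So $F'(Q)\neq0$ in
this sector for $|\zeta|\geq R_0(\varphi_0)$. Also, the equation
$\sqrt F=\lambda$ has a holomorphic solution $\zeta(\lambda)=\lambda+o(1)$ for
large $\lambda$ in the sector, and it is real for real $\lambda$.

\begin{proposition}[Existence]\label{pro:exist}
Let $\varphi_0<\pi/2$, $\ell<\pi$ and $\delta>0$. Let $\K$ be a compact subset
of the unit disc on which $F'\neq0$, and put
\[
\mathcal Q_\omega=\K\cup\big\{e^{-\pi^2/\zeta}:\
R_0\leq|\zeta|\leq\ell\omega^{-1/2},\ |\arg\zeta|\leq\varphi_0\big\}.
\]
For small $\omega$ in an admissible sequence and $Q\in\mathcal Q_\omega$,
equation \eqref{eq:E} with $\epsilon=\omega^2F(Q)$ has an odd analytic solution
$x(s,Q)=2\pi s+u(2\pi s)$. It is holomorphic in $Q$ in the interior of
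$\mathcal Q_\omega$, real for real $Q$, and equal to $2\pi s$ for $Q=0$.
Uniformly in $Q$,
\begin{equation}\label{eq:close}
x'=P'\big(1+O(\sqrt\omega)\big)\quad\text{on }\R .
\end{equation}
If $|\sqrt\omega\,\zeta|\geq\delta$, then
$\sigma(u)\geq\sqrt\omega\,\big(H(\sqrt\omega\,\zeta)-\delta\big)$.
\end{proposition}

This proposition produces $u^+$, and the next one refers to it.

\begin{proposition}[Upper bound for the strip]\label{pro:strip}
For real $w\in(\pi/\sqrt2,\pi)$ we have $\limsup S_\omega(w)\leq H(w)$ along
every admissible sequence.
\end{proposition}

\begin{proposition}[Absence of circles]\label{pro:none}
Let $0<\delta<1$. For small $\epsilon>0$, the map $T_\epsilon$ has no invariant
circle of rotation number $0<\omega\leq(1-\delta)\epsilon/\pi^2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{the:main}]
(i) The Taylor coefficients of $F$ are non--negative and $F'(0)>0$, so $F'>0$ on
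$[0,1)$. Apply Proposition~\ref{pro:exist} with $\K$ a thin neighbourhood of
$[0,e^{-\pi^2/(2R_0)}]$, and with $\varphi_0,\ell$ such that
$\mathcal C\subset\{|w|<\ell,\ |\arg w|<\varphi_0\}$. Near $Q=0$ the solution
$u$ is holomorphic in $\epsilon$, has zero mean and vanishes at $\epsilon=0$. It
is therefore the sum of the Lindstedt series. The real inverse of $F$, followed
by $\zeta=\zeta(w/\sqrt\omega)$, gives the required continuation. By uniqueness
of continuation it does not depend on the choices made. Since $\delta$ is
arbitrary, we also get $S_\omega\geq H-o(1)$ on $\mathcal C$.

(ii) Wherever the continuation exists, the functions
$|k|^{-1}\ln|\hat u_k(\omega w^2)|$ are subharmonic and locally uniformly
bounded above. By Fatou's lemma,
\begin{equation}\label{eq:mean}
S_\omega(w)\geq\frac1{\pi r^2}\int_{D(w,r)}S_\omega
\end{equation}
for every disc $D(w,r)$ whose closure lies in the domain of continuation. The
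function $f_\omega=S_\omega-H$ satisfies the same inequality in $\D$, and
$f_\omega\geq-o(1)$ locally uniformly.

Let $U\subset\D$ be the open set of points near which $f_\omega\to0$ in $L^1$.
By Proposition~\ref{pro:strip} and \eqref{eq:mean}, $U$ is not empty. Let
$w_*\in\D\cap\overline U$, and take $r$ with $D(w_*,4r)\subset\D$. There are
points $w_\omega\in D(w_*,r)$ with $f_\omega(w_\omega)\to0$. The mean value
inequality on $D(w_\omega,2r)\supset D(w_*,r)$ shows that $w_*\in U$. Hence
$U=\D$.

(iii) Suppose that the continuation exists along a subsequence. Since
$\Delta\cap\D$ is convex, it agrees with $u^+$ on any given compact subset of
$\Delta\cap\D$ for small $\omega$. Choose $w_0\in\partial\D\setminus\{0\}$ and
$r>0$ with $D(w_0,4r)\subset\Delta$, and a closed disc
$D_1\subset D(w_0,r)\cap\D$. As $S_\omega\geq0$, for all $w\in D(w_0,r)$ we have
\[
S_\omega(w)\geq\frac1{4\pi r^2}\int_{D_1}S_\omega
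\longrightarrow\frac1{4\pi r^2}\int_{D_1}H=:c>0 .
\]
By (ii), $H\geq c$ on $D(w_0,r)\cap\D$. This contradicts $H(w_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:real}]
Along an admissible sequence, the solution just constructed is real for
$0\leq\epsilon\leq(\pi^2-\delta)\omega$, and $x'>0$ by \eqref{eq:close}. It
therefore parametrises an analytic invariant circle. So
$\epsilon_{crit}(\omega)\geq(\pi^2-o(1))\omega$. The sequence $\omega_n$ of the
Introduction has $\omega_{n+1}/\omega_n\to1$, which gives
$\omega^+(\epsilon)\leq(1+o(1))\epsilon/\pi^2$. The opposite inequalities follow
from Proposition~\ref{pro:none}, which needs no arithmetic condition.
\end{proof}

\subsection{The complex pendulum.}

Fix $\varphi_0<\pi/2$ and $0<\eta<1/2$. We consider two kinds of nomes, and we
attach three numbers to each:
\begin{itemize}
\item[(A)] $Q=e^{-\pi^2/\zeta}$ with $|\zeta|\geq R$ and
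$|\arg\zeta|\leq\varphi_0$. Here $L=|\zeta|$, $a=\Re\zeta$ and
$b=(1-\eta)\frac\pi2\Re\zeta^{-1}$.
\item[(B)] $Q$ in a compact set $\K$ on which $F'\neq0$. Here $L=1$, $a=0$ and
$b=b_0$.
\end{itemize}
In both cases $b\asymp1/L$, $1+a\asymp L$ and $|F|\leq CL^2$. We use the weight
\[
m(s)=\exp\big(-a\dist(\Re s,\tfrac12+\Z)\big).
\]
Constants may depend on $\varphi_0,\eta,\K$, but not on $Q$ or $\omega$.

\begin{lemma}\label{lem:pend}
If $R=R(\varphi_0,\eta)$ is large and $b_0=b_0(\K)$ is small, then $P\in\X_b$
and, on $\Sigma_b$,
\[
|P'|\asymp Lm,\qquad|\sin P|\leq Cm,\qquad|\cos P|\leq C .
\]
Moreover $|\av{P'^{-2}}|\asymp\av{|P'|^{-2}}\asymp L^{-3}e^a$.
\end{lemma}

\begin{proof}
Case (B). The function $P'=4\mathrm K\mathrm k'/\dn(2\mathrm Ks)$ has no zeros
or poles for $2\pi|\Im s|<\ln(1/|Q|)$. The mean of $\dn^2$ is
$\mathrm E/\mathrm K$. Also $d(\mathrm{kK})/d\mathrm k=\mathrm E/\mathrm k'^2$
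and $dQ/d\mathrm k=\pi^2Q/(2\mathrm k\mathrm k'^2\mathrm K^2)$. Hence
\[
\av{P'^{-2}}=\frac{\mathrm E}{16\,\mathrm k'^2\mathrm K^3},\qquad
F'(Q)=\frac{16\,\mathrm k^2\mathrm K^3\mathrm E}{\pi^2Q}.
\]
The functions $\mathrm K$, $\mathrm k'$ and $\mathrm k^2/Q$ are holomorphic and
zero--free for $|Q|<1$. So $\av{P'^{-2}}\neq0$ on $\K$, and the claims follow by
compactness.

Case (A). Work in the wider strip
$|\Im s|\leq(1-\frac\eta2)\frac\pi2\Re\zeta^{-1}$. There $\zeta s$ stays at a
distance bounded below from the zeros of $\cosh$, so
$|\cosh\zeta s|\asymp e^{a|\Re s|}$. For $|\Re s|\leq\frac12$, the terms
$n=0,-1$ of the sum in \eqref{eq:poisson} add up to
\[
\frac{2\cosh(\zeta/2)\cosh\zeta s}
{\cosh\zeta(s-\frac12)\,\cosh\zeta(s+\frac12)},
\]
whose modulus is $\asymp m$. The other terms are $O(e^{-a}m)$ in total. So
$|P'|\asymp Lm$. On $\Sigma_b$, Cauchy's inequality gives
$|\sin P|=|P''/F|\leq Cm$, and hence $|\cos P|\leq C$.

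For real $|s|\leq\frac14$ the same formula gives
$P'=8\zeta e^{-\zeta/2}\cosh(\zeta s)\,(1+O(e^{-a/2}))$. For
$\frac14\leq|s|\leq\frac12$ we have $|P'|^{-2}\leq CL^{-2}e^{a/2}$. Therefore
\[
\av{P'^{-2}}=\frac{e^\zeta}{32\zeta^3}\big(1+O(Le^{-a/2})\big).\qedhere
\]
\end{proof}

\subsection{Exponentially accurate approximate solutions.}

\begin{lemma}\label{lem:approx}
Let $Q$ be of kind (A) or (B), with $L\leq4\omega^{-1/2}$, and let
$\epsilon=\omega^2F(Q)$. For small $\omega$ there is $\bar x\in\X_b$ such that
\begin{equation}\label{eq:xbar}
\bar x'=P'\big(1+O(\sqrt\omega)\big),\qquad|\bar x''/\bar x'|\leq CL
\qquad\text{on }\Sigma_{(1-\eta)b},
\end{equation}
and, for $0<r\leq(1-\eta)b$,
\begin{equation}\label{eq:err}
|\E(\bar x)|_r\leq C\omega^{-1}\exp\big(-2\pi(1-\eta)(b-r)/\omega\big).
\end{equation}
\end{lemma}

\begin{proof}
For odd periodic holomorphic $f$ on $\Sigma_b$ let $\|f\|_j=\sup|f|/m^j$.

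\emph{The modified equation.} Let $\chi$ be a real even function of Gevrey class
$3/2$, with compact support in $(-2\pi,2\pi)$, and equal to $1$ for
$|\xi|\leq2\pi(1-\eta)$. Put
\[
\beta(\xi)=\chi(\xi)\Big(\frac1{4\sin^2(\xi/2)}-\frac1{\xi^2}\Big)
=\int_\R\check\beta(t)e^{-i\xi t}dt,\qquad
Bf(s)=\int_\R\check\beta(t)f(s-\omega t)\,dt .
\]
The function $\beta$ has the same Gevrey class, so the real even kernel
satisfies $|\check\beta(t)|\leq Ce^{-c|t|^{2/3}}$. On the other hand
\[
m(s-\omega t)/m(s)\leq e^{a\min(\omega|t|,1)}\leq e^{4\sqrt{|t|}} .
\]
Thus $\|Bf\|_1\leq C\|f\|_1$. We shall solve
\begin{equation}\label{eq:mod}
(\bar x+\epsilon B\sin\bar x)''=F\sin\bar x .
\end{equation}

\emph{The linearised pendulum.} For odd periodic $f$, an odd periodic solution
of $y''-F\cos P\;y=f$ is
\[
Gf(s)=P'(s)\int_0^s\frac{I-c}{P'^2},\qquad
I(s)=\int_0^sP'f,\qquad c=\frac{\av{IP'^{-2}}}{\av{P'^{-2}}}.
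\]
For $|\Re s|\leq\frac12$ we integrate from $0$ to $\Re s$ and then vertically.
Along this path $\int m^j\leq Cm(s)^j/L$ for $j=1,\dots,4$, and
$\int|P'|^{-2}\leq CL^{-3}e^a$. For $j=1,3$ it follows that
$|I|\leq Cm^{j+1}\|f\|_j$, so $|IP'^{-2}|\leq CL^{-2}m^{j-1}\|f\|_j$. The
integral of $|IP'^{-2}|$, along the path or over a period, is therefore at most
$CL^{-2}\|f\|_1$, and also at most $CL^{-3}\|f\|_3$. By the last claim of
Lemma~\ref{lem:pend}, the term containing $c$ obeys the same bounds. Hence
\begin{equation}\label{eq:green}
\|FGf\|_1\leq CL\|f\|_1,\qquad\|FGf\|_1\leq C\|f\|_3 .
\end{equation}

\emph{The fixed point.} Write $\bar x=P+v$ and
\[
V(v)=\epsilon B\sin(P+v),\qquad
N(v)=\sin P\,(\cos v-1)+\cos P\,(\sin v-v).
\]
Equation \eqref{eq:mod} holds if
\[
v=\Phi(v):=-V(v)+FG\big(N(v)-V(v)\cos P\big).
\]
Consider the ball $\|v\|_1\leq\nu\leq1$. There $V$ has size and Lipschitz
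constant $O(|\epsilon|)$ in $\|\cdot\|_1$. The map $N$ vanishes at $0$ and has
Lipschitz constant $O(\nu)$ from $\|\cdot\|_1$ to $\|\cdot\|_3$. Now
$L|\epsilon|\leq C\omega^2L^3\leq C\sqrt\omega$. By \eqref{eq:green},
$\|\Phi(0)\|_1\leq C\sqrt\omega$, and $\Phi$ has Lipschitz constant
$O(\sqrt\omega+\nu)$. So the iterates of $0$ converge to a fixed point with
$\|v\|_1\leq C\sqrt\omega$. Cauchy's inequality on discs of radius $\eta b$
gives \eqref{eq:xbar}.

\emph{The error.} Let $\hat x_k$ and $\hat f_k$ be the Fourier coefficients of
$\bar x-2\pi s$ and of $\sin\bar x$, and let $\xi=2\pi k\omega$. For $k\neq0$,
\eqref{eq:mod} reads $\hat x_k=-\epsilon(\xi^{-2}+\beta(\xi))\hat f_k$. When
$|k|\omega\leq1-\eta$, this says that
$-4\sin^2(\xi/2)\hat x_k=\epsilon\hat f_k$. So the odd function $\E(\bar x)$ has
no harmonics with $|k|\leq(1-\eta)/\omega$. It is bounded by a constant on
$\Sigma_b$, and summing the remaining harmonics gives \eqref{eq:err}.
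\end{proof}

\subsection{Convergence to an exact solution.}

The lemma below has a smallness condition which is linear in $M$. This is
essential, because $M$ will be of order $e^a$, and a higher power would spoil
the constant $\pi^2$.

\begin{lemma}\label{lem:kam}
There is $A=A(\tau)$ with the following property. Let
$0<\gamma\leq\gamma(\omega)$, $r>\gamma$ and $\epsilon\in\C$. Let $x\in\X_r$
have a zero--free derivative, and put
\[
\alpha(s)=x'(s)x'(s+\omega),\qquad M=|1/\alpha|_r,\qquad\RR=x'\E(x).
\]
Assume that
\begin{equation}\label{eq:hyp}
|x''/x'|_r\leq\gamma^{-1},\qquad
\av{|1/\alpha|}\leq\gamma^{-1}|\av{1/\alpha}|,\qquad
M|\RR|_r\leq\gamma^A .
\end{equation}
Then there is $x_*\in\X_{r-\gamma}$ with $\E(x_*)=0$ and
$|x_*'/x'-1|_{r-\gamma}\leq\gamma$.
\end{lemma}

\begin{proof}
Here constants depend only on $\tau$. Note that $\gamma\leq\frac12$.

\emph{One step.} Assume the first two bounds of \eqref{eq:hyp} with $2/\gamma$
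in place of $1/\gamma$, and assume $|1/\alpha|_r\leq2M$. Let
$\delta\leq\gamma/6$ and $3\delta<r$. If $\av f=0$, the zero--mean solution of
$y(s+\omega)-y(s)=f(s)$ satisfies
$|y|_{r-\delta}\leq C\gamma^{-1}\delta^{-\tau-1}|f|_r
\leq C\delta^{-\tau-2}|f|_r$. As $\RR$ is odd, we can solve
\begin{align*}
y(s)-y(s-\omega)&=-\RR(s),&\av{y/\alpha}&=0,\\
\phi(s+\omega)-\phi(s)&=p(s):=y(s)/\alpha(s),&\av\phi&=0 .
\end{align*}
The normalisation of $y$ costs a factor $1+2/\gamma$. Thus
\[
|y|_{r-\delta}\leq C\delta^{-\tau-3}|\RR|_r,\qquad
|\phi|_{r-2\delta}\leq W:=C\delta^{-2\tau-5}M|\RR|_r .
\]
Both $y$ and $\alpha$ are invariant under $s\mapsto-s-\omega$, so $\phi$ is odd.
Suppose that $W\leq\delta^3$, and put
$\tilde x(s)=x(s+\phi(s))\in\X_{r-3\delta}$. With $t=s+\phi(s)$ we have the
identity
\begin{align*}
\E(\tilde x)(s)=\E(x)(t)&+\big[x(t+\omega+p(s))-x(t+\omega)\big]\\
&+\big[x(t-\omega-p(s-\omega))-x(t-\omega)\big].
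\end{align*}
Moving the argument of $x'$ by at most $W$ changes it by a factor
$1+O(W/\delta)$. So, after multiplication by $x'(t)$, the two brackets become
$y(s)(1+O(W/\delta))$ and $-y(s-\omega)(1+O(W/\delta))$. The first term becomes
$\RR(s)+O(W|\RR|_r/\delta)$. The main terms cancel, and
$\tilde\RR=\tilde x'\E(\tilde x)$ satisfies
\[
M|\tilde\RR|_{r-3\delta}\leq C\delta^{-3\tau-9}(M|\RR|_r)^2 .
\]
On $\Sigma_{r-3\delta}$ we also have
\[
|\tilde x'/x'-1|\leq CW/\delta,\qquad
|\tilde x''/\tilde x'|\leq|x''/x'|_r+CW/\delta^2 .
\]

\emph{Iteration.} Start from $x_0=x$ and use $\delta_n=2^{-n}\gamma/6$, so that
$3\sum\delta_n=\gamma$. For large $A$ we get $M|\RR_n|\leq\delta_n^{A/4}$ by
induction. Indeed $\gamma^A\leq(\gamma/6)^{A/4}$, and the inductive step needs
only $C\delta_n^{-3\tau-9}(2\delta_n)^{A/4}\leq1$. Enlarging $A$, we obtain at
every step
\[
W_n\leq\delta_n^3,\qquad|x_n'/x'-1|\leq\gamma/10,\qquad
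|x_n''/x_n'|\leq2/\gamma .
\]
Then $|\alpha/\alpha_n-1|\leq\gamma/4$, which gives the two assumptions on
$\alpha_n$ needed for the next step. The $x_n'$ converge uniformly on
$\Sigma_{r-\gamma}$, and $\E(x_n)=\RR_n/x_n'\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:exist}]
We choose $\eta$ below, and we add to $\K$ the nomes of the sector with
$R_0\leq|\zeta|\leq R(\varphi_0,\eta)$. Every $Q\in\mathcal Q_\omega$ is then of
kind (A) or (B). Define $r$ and $\gamma$ by
\begin{equation}\label{eq:rgamma}
2\pi r=2\pi(1-\eta)b-\frac{\omega a+\eta\sqrt\omega}{1-\eta},\qquad
\gamma=\exp\Big(-\frac{\eta}{2A\sqrt\omega}\Big).
\end{equation}
In case (B), $r$ is bounded below. In case (A), with $w=\sqrt\omega\,\zeta$,
\[
\frac{2\pi r}{\sqrt\omega}
=(1-\eta)^2\Re\frac{\pi^2}w-\frac{\Re w+\eta}{1-\eta}.
\]
Take $\eta$ so small that this has a positive lower bound for $0<|w|\leq\ell$,
$|\arg w|\leq\varphi_0$, and exceeds $H(w)-\delta/2$ when also $|w|\geq\delta$.

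For small $\omega$ we have $r\geq2\gamma$, and $\gamma\leq\gamma(\omega)$ by
admissibility. We apply Lemma~\ref{lem:kam} to $\bar x$. By \eqref{eq:xbar},
$\alpha=P'^2(1+O(\sqrt\omega))$. Together with Lemma~\ref{lem:pend}, this gives
the first two conditions of \eqref{eq:hyp}, and $M\leq Ce^a$. By \eqref{eq:err}
and \eqref{eq:rgamma},
\[
M|\RR|_r\leq C\omega^{-2}\exp\big(a-2\pi(1-\eta)(b-r)/\omega\big)
\leq C\omega^{-2}e^{-\eta/\sqrt\omega}\leq\gamma^A .
\]
We obtain a solution $x\in\X_{r-\gamma}$ with
\begin{equation}\label{eq:expclose}
|x'/\bar x'-1|_{r-\gamma}\leq\gamma .
\end{equation}
This gives \eqref{eq:close} and $\sigma(u)\geq2\pi(r-\gamma)$.

For fixed $\omega$ and $\eta$, the formulas defining the iterates in
Lemmas~\ref{lem:approx} and~\ref{lem:kam} do not involve $L,a,b,r$. They
preserve holomorphic dependence on $Q$, and reality for real $Q$. They leave
$2\pi s$ unchanged when $Q=0$. The convergence is uniform in $Q$, so the limit
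has the same properties.
\end{proof}

\subsection{Invariant circles near the separatrices.}

Now $\epsilon=h^2$ is real and $h\to0^+$. Define $\mu>0$ by
$2\cosh\mu=2+\epsilon$, so that $\mu=h+O(h^3)$. We write $O^*(Z)$ for a quantity
bounded by $e^{o(1/h)}Z$, uniformly in the other variables. This notation
absorbs all powers of $h$.

The involution $(x,y)\mapsto(2\pi-x,\,y+\epsilon\sin x)$ conjugates $T_\epsilon$
to its inverse. It sends the graph of a function $g$ to the graph of
$g^*(\xi)=g(2\pi-\xi)-\epsilon\sin\xi$, and it preserves the rotation number of
an invariant circle. We use two known facts \cite{Gelfreich}; see also
\cite{Suris} for the non--vanishing of the constant $\Theta$.
\begin{itemize}
\item[(G1)] The first arc of the unstable manifold of $(0,0)$ over
$[0,\frac{3\pi}2]$ is the graph of a function $g^u$, positive except at $0$, and
$g^u(\xi)/h\to2\sin(\xi/2)$ uniformly. The corresponding stable arc of
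$(2\pi,0)$ is the graph of $g^s=(g^u)^*$.
\item[(G2)] The lobes adjacent to the homoclinic point over $\xi=\pi$ have area
asymptotic to $\frac2\pi\Theta e^{-\pi^2/\mu}$, where $\Theta=1118.8277\ldots$
\cite[Corollary~1.3]{Gelfreich}.
\end{itemize}
These lobes lie over the interval $I_h=[\pi-3h,\pi+3h]$. Hence, for small $h$,
\begin{equation}\label{eq:split}
\max_{I_h}|g^u-g^s|\geq e^{-\pi^2/h}.
\end{equation}
Note also that for every $g$,
\begin{equation}\label{eq:refl}
(g-g^s)(\xi)=(g^*-g^u)(2\pi-\xi).
\end{equation}

\begin{lemma}\label{lem:shadow}
Let the graph of $g$ be an invariant circle of rotation number $\omega>0$. Let
$N\asymp h^{-2}$ be an integer with $N+2<1/(2\omega)$. For $\xi\in I_h$, let
$x_n$ and $X_n$ be the abscissae of the $n$--th preimages of $(\xi,g(\xi))$ and
$(\xi,g^u(\xi))$, and put $d_n=X_n-x_n$. Then $d_1=(g-g^u)(\xi)$ and, for
$1\leq n\leq N$,
\begin{gather}
0<x_n<X_n=O^*(e^{-hn}),\qquad d_n=O^*(e^{-h(2N-n)}),\label{eq:sh1}\\
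X_{n+1}-e^{-\mu}X_n=O^*(e^{-3hn}),\qquad
d_{n+1}-e^\mu d_n=O^*(e^{-h(2N+n)}).\label{eq:sh2}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Ordering.} Let $f$ be the lift of the circle map, so that
$f^{-1}(\xi)=\xi-g(\xi)$ is increasing. Since $\omega>0$, we have $g>0$, and the
circle does not meet the unstable manifold. Hence $g>g^u$ on
$[0,\frac{3\pi}2]$, and $x_n<X_n$ by induction. In particular
$f^{-2}(\pi)<\pi-3h$. By \eqref{eq:rec}, $f^{-n}(0)=-f^n(0)$. If $2n\omega<1$,
then $f^{2n}<\mathrm{id}+2\pi$, and so $f^n(0)<\pi$. Thus
$x_n\geq f^{-n-2}(\pi)>0$ for $n\leq N$.

\emph{Decay of $X_n$.} The sequence $X_{n+1}=X_n-g^u(X_n)$ decreases to $0$. By
(G1), $X_{\lfloor t/h\rfloor}\to4\arctan e^{-t}$ for every $t\geq0$. So
$X_n<\pi/2$ for $n\geq1/h$, and $X_{n_1}=o(1)$ for $n_1=\lceil h^{-3/2}\rceil$.
The quantity $Y_n=X_{n+1}-e^{-\mu}X_n$ satisfies
$Y_n-e^\mu Y_{n-1}=\epsilon(\sin X_n-X_n)$. Therefore
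\[
0\leq Y_n=\epsilon\sum_{j\geq1}e^{-\mu j}(X_{n+j}-\sin X_{n+j})\leq hX_n^3 .
\]
It follows that $X_{n+1}\leq e^{-h+o(h)}X_n$ for $n\geq n_1$. This proves both
claims on $X_n$.

\emph{Growth of $d_n$.} We have $d_0=0$ and
$d_{n+1}-2d_n+d_{n-1}=\epsilon c_nd_n$, where $c_n$ is the cosine of a point of
$(x_n,X_n)$. From $c_n\leq1$ we get $d_n\leq d_1\sinh(\mu n)/\sinh\mu$. Since
$c_n\geq0$ for $1/h\leq n\leq N$,
\[
d_{n+1}-d_n\geq d_1-\epsilon\sum_{j\leq1/h}d_j
\geq\big(2-\cosh1-o(1)\big)d_1>0 .
\]
For $n_1\leq n\leq N$ we have $2+\epsilon c_n\geq2\cosh h'$ with $h'\sim h$. So
$d_{n+1}-e^{-h'}d_n\geq e^{h'}(d_n-e^{-h'}d_{n-1})$, and
\[
X_N\geq d_N\geq e^{h'(N-n)}(1-e^{-h'})\,d_n .
\]
This proves \eqref{eq:sh1} for $n\geq n_1$. For smaller $n$ we use monotonicity
and $hn_1=o(1/h)$. Finally
\[
d_{n+1}-e^\mu d_n
=e^{-\mu n}d_1+\epsilon\sum_{j=1}^ne^{-\mu(n-j)}(c_j-1)d_j ,
\]
and $|c_j-1|\leq X_j^2$. Every term is $O^*(e^{-h(2N+n)})$.
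\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:none}]
Suppose that the graph of $g$ is such a circle. Apply Lemma~\ref{lem:shadow} to
$g$ and to $g^*$, with $N=\lfloor\pi^2/(2(1-\delta)\epsilon)\rfloor-3$. By
\eqref{eq:refl}, both $g-g^u$ and $g-g^s$ are $O^*(e^{-\pi^2/((1-\delta)h)})$ on
$I_h$. This contradicts \eqref{eq:split}.
\end{proof}

\subsection{Upper bound for the analyticity strip.}

We shall show that a strip wider than predicted would make the splitting too
small. First we need to know that a solution cannot be large well inside its
strip. As in Ushiki's theorem \cite{Ushiki}, the reason is that the map is
entire.

\begin{lemma}\label{lem:apriori}
Let $0<|\epsilon|\leq1$, and let $u$ be an odd solution of \eqref{eq:hull} with
$\sigma(u)>\sigma_0$, where $0<\sigma_0\leq1$. Then
$M(r)=\max_{|\Im\theta|\leq r}|u|$ satisfies
$M(r)\leq C|\epsilon|^{-1}(\sigma_0-r)^{-2}$ for $0\leq r<\sigma_0$, with an
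absolute constant $C$.
\end{lemma}

\begin{proof}
Since $|\sin z|\geq\frac12|\Im z|^2$, equation \eqref{eq:hull} gives
$|\Im u|\leq1+\sqrt{8M(r')/|\epsilon|}$ for $|\Im\theta|\leq r'$. Take
$r'=(r+\sigma_0)/2$. The Schwarz integral formula on discs of radius $r'-r$
bounds $u'$ in terms of $\Im u$. As $u$ is periodic and $u(0)=0$, we get
\[
M(r)\leq C(\sigma_0-r)^{-1}\big(1+\sqrt{M(r')/|\epsilon|}\big).
\]
So the finite number $Z=\sup_r(\sigma_0-r)^2M(r)$ satisfies
$Z\leq C+C\sqrt{Z/|\epsilon|}$, and hence $Z\leq C/|\epsilon|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:strip}]
Put $h=w\sqrt\omega$, $\lambda=h/\omega$ and $\kappa=\pi^2/w^2-1\in(0,1)$. Then
\[
\pi^2/h=(1+\kappa)\lambda,\qquad\sqrt\omega\,H(w)=\kappa\lambda\omega,\qquad
\zeta=\lambda+o(1).
\]
Suppose that $\sigma(u^+)\geq(\kappa+3\delta)\lambda\omega$ along a subsequence,
where $\delta>0$ and $\kappa+3\delta<1$. The odd function $z(t)=x(\omega t)$
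solves
\[
z(t+1)-2z(t)+z(t-1)=\epsilon\sin z(t)
\]
in the interior of $\Pi_3$, where
$\Pi_j=\{2\pi|\Im t|\leq(\kappa+j\delta)\lambda\}$.

\emph{Step 1: size near the saddle.} We may construct $x$ with $\eta$ so small
that \eqref{eq:xbar} holds on $\omega\Pi_3$. The periodic function
$z(t)-\bar x(\omega t)$ is $O(\gamma)$ on $\R$ by \eqref{eq:expclose}. It is
$O(\omega^{-2})$ on $\Pi_2$ by Lemma~\ref{lem:apriori}. Since $\gamma$ is
exponentially small, the three lines theorem shows that it is $o(1)$ on $\Pi_1$.

Integrating \eqref{eq:xbar} from $0$ gives $|\bar x|\leq Cm$ for
$|\Re s|\leq\frac12$. Hence $z=o(1)$ on the part of $\Pi_1$ where
$|\Re t|\leq(\frac12-\lambda^{-1/2})/\omega$. There the equation gives
\[
|z(t+1)|+|z(t-1)|\geq2\cosh h'\,|z(t)|,\qquad h'\sim h .
\]
So on each progression $t+\Z$ in this rectangle, $|z(t)|/\cosh(h'\Re t)$ takes
its maximum at an end. It follows that $z(t)=O^*(e^{-\lambda/2})$ for
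$t\in\Pi_1$ with bounded real part.

\emph{Step 2: the amplitude is almost constant.} Let
\[
p(t)=z(t+1)-e^{-\mu}z(t),\qquad f(t)=e^{-\mu t}p(t).
\]
Then $p(t+1)-e^\mu p(t)=\epsilon\big(\sin z(t+1)-z(t+1)\big)$. For $t\in\Pi_1$
with bounded real part, we get $f(t)=O^*(e^{-\lambda/2})$ and
$f(t+1)-f(t)=O^*(e^{-3\lambda/2})$. For bounded real $t$ write
\[
f'(t)=\frac1{2\pi i}\oint f(t+v)\frac{\pi^2}{\sin^2\pi v}\,dv ,
\]
over the boundary of $\Pi_1\cap\{|\Re v|\leq\frac12\}$. The vertical sides
cancel up to $O^*(e^{-3\lambda/2})$. On the horizontal sides the kernel is
$O(e^{-(\kappa+\delta)\lambda})$. Hence, for bounded real $t$,
\begin{equation}\label{eq:amp}
|p(t)-f(0)e^{\mu t}|+|p'(t)-\mu f(0)e^{\mu t}|
=O^*\big(e^{-(\frac12+\kappa+\delta)\lambda}\big).
\end{equation}

\emph{Step 3: transport to $I_h$.} Let the graph of $g$ be the invariant circle
parametrised by $z$. We have $z(\frac1{2\omega})=\pi$ and, on $\R$,
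$z'(t)\asymp h\,m(\omega t)$. So every $\xi\in I_h$ is $z(t_0)$ with
$t_0=\frac1{2\omega}+O(1)$. Apply Lemma~\ref{lem:shadow} with
$N=\lfloor\frac1{2\omega}\rfloor-3$, so that $2hN=\lambda+o(1)$ and
$x_n=z(t_0-n)$.

The sequence $J_n=z'(t_0-n)$ solves the linearised equation, and
$J_n=O^*(e^{-hn})$ for $n\leq N$. The Wronskian $W_n=J_nd_{n+1}-J_{n+1}d_n$
satisfies
\[
|W_n-W_{n-1}|=\epsilon J_n|\sin X_n-\sin x_n-d_n\cos x_n|
\leq\epsilon J_nX_nd_n^2=O^*(e^{-2\lambda}).
\]
Therefore $z'(t_0)(g-g^u)(\xi)=W_0=W_N+O^*(e^{-2\lambda})$.

Put $t=t_0-N$, which is bounded. By oddness of $z$ and by \eqref{eq:sh2},
\[
p(-t)=e^{-\mu}x_N-x_{N+1}=2d_N\sinh\mu+O^*(e^{-3\lambda/2}).
\]
Also $W_N=(e^\mu J_N-J_{N+1})d_N+O^*(e^{-2\lambda})$, and
$e^\mu J_N-J_{N+1}=e^\mu p'(t-1)$. With \eqref{eq:amp} we find
\begin{equation}\label{eq:wr}
z'(t_0)\,(g-g^u)(\xi)
=\frac{\mu f(0)^2}{2\sinh\mu}+O^*\big(e^{-(1+\kappa+\delta)\lambda}\big).
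\end{equation}

\emph{Step 4: conclusion.} The main term in \eqref{eq:wr} does not depend on
$\xi$. From $z(\omega^{-1}-t)=2\pi-z(t)$ we get $g^*=g$ and
$z'(\omega^{-1}-t_0)=z'(t_0)$. By \eqref{eq:refl}, formula \eqref{eq:wr} at
$2\pi-\xi$ is the same formula at $\xi$ with $g^s$ in place of $g^u$.
Subtracting, and using $z'(t_0)\asymp h$, we obtain
$g^u-g^s=O^*(e^{-\pi^2/h-\delta\lambda})$ on $I_h$. Since $\lambda=w^2/h$, this
contradicts \eqref{eq:split}.
\end{proof}

\section{Geometry of the domain of analyticity.}

We now prove Theorem~\ref{the:star}. Proposition~\ref{pro:exist} allows any
compact set of nomes that avoids the critical points of $F$. So it remains to
describe the inverse of $F$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:inverse}
The inverse germ of $F$ at $0$ extends holomorphically to
$\C\setminus\{iy:y\in\R,\ |y|\geq c_*\}$, with values in the unit disc. The
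point $Q_*=i\sqrt\Lambda$ is a simple critical point of $F$, and $F$ maps
$[0,Q_*)$ diffeomorphically onto $[0,ic_*)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{the:star}]
(i) Let $\K$ be the image of the closed disc of radius $c_*-\delta$ under this
inverse. Proposition~\ref{pro:exist} gives
$\rho_{crit}\geq(c_*-\delta)\omega^2$ for small $\omega$.

Suppose that $\rho_{crit}\geq(c_*+\delta)\omega^2$ along a subsequence. Let $U$
be the union of a small annulus around $Q_*$ and a thin neighbourhood of the
segment joining it to $0$. We choose it so that $F'\neq0$ and $|F|<c_*+\delta$
on $\K=\overline U$, and so that $U$ contains two points $Q_1\neq Q_2$ with
$F(Q_1)=F(Q_2)$. For each real $s$, the identity theorem shows that
$x(s,Q)-2\pi s$ equals the sum of the Lindstedt series at
$\epsilon=\omega^2F(Q)$ for all $Q\in U$. Thus $x(\cdot,Q_1)=x(\cdot,Q_2)$.
Letting $\omega\to0$ in \eqref{eq:close}, we get $P(\cdot,Q_1)=P(\cdot,Q_2)$.
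This is impossible, because the first Fourier coefficient of $P$ is a multiple
of $Q/(1+Q^2)$, which is injective in the unit disc.

(ii) At $\epsilon=\pm\omega z$ we have $a\asymp L\asymp\omega^{-1/2}$. By
\eqref{eq:close} and Lemma~\ref{lem:pend},
\begin{align*}
|1+\partial_\theta u^+(0,\omega z)|&\asymp Le^{-a/2}\to0,\\
|1+\partial_\theta u^-(0,\omega z)|
&=|1+\partial_\theta u^+(\pi,-\omega z)|\asymp L\to\infty .
\end{align*}

(iii) For large values of $F$ in the right half--plane, the inverse in
Lemma~\ref{lem:inverse} coincides with $e^{-\pi^2/\zeta(\sqrt F)}$, since the
two agree on the real axis. So, for suitable $\K$, $\ell$ and $\varphi_0$, the
map $\epsilon\mapsto F^{-1}(\epsilon/\omega^2)$ sends the sector
$|\epsilon|\leq(\pi^2-\delta)\omega$, $|\arg\epsilon|\leq\frac\pi2-\delta$ into
the interior of $\mathcal Q_\omega$. This sector therefore lies in
$\mathcal S(\omega)$, and the radial continuation there is $u^+$. By symmetry
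the opposite sector lies in $\mathcal S(\omega)$, with continuation $u^-$. This
proves the first claim.

Now let an open disc $\Delta\not\subset\mathcal S_0$ lie in
$\mathcal S(\omega)/\omega$ along a subsequence. Suppose first that $\Delta$
meets $\{|z|>\pi^2\}$. As $\mathcal S(\omega)$ is star--shaped,
$\mathcal S(\omega)/\omega$ then contains a fixed disc centred at a point with
$|z|=\pi^2$ and $\Re z\neq0$. Up to the symmetry, this contradicts
Theorem~\ref{the:main}(iii). Otherwise $\Delta$ contains a small disc centred at
a point $iy$ with $0<|y|<\pi^2$. The radial continuation is holomorphic there.
It agrees with $u^+$ on one open subset and with $u^-$ on another. So $u^+=u^-$
on the small disc, which contradicts (ii).
\end{proof}

\section{Conclusions.}

The linear scaling law at the fundamental resonance is not special to real
parameters. It holds with the same constant $\pi^2$ throughout the slit plane,
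and the single harmonic function $H$ gives both the domain in $\epsilon$ and the
strip in $\theta$. The quadratic law for $\rho_{crit}$ has a different origin,
namely two critical points of the period function of the complex pendulum. The
continuations through the positive and the negative axis give two different
complex invariant curves for the same $\epsilon$ and $\omega$.

Our description of the boundary concerns open sets of fixed size in the variable
$\epsilon/\omega$. It does not exclude continuation along channels whose width
is $o(\omega)$, and it says nothing on the fine structure of the boundary for
fixed $\omega$. The proof also relies on (G2), which concerns the resonance
$0/1$. For the other resonances we expect the following.

\begin{conjecture}
Let $\omega\to p/q$ along suitable Diophantine numbers. After division by
$|\omega-p/q|^{1/q}$, the Mittag--Leffler star of the Lindstedt series tends, in
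the sense of Theorem~\ref{the:star}(iii), to a disc cut along the $2q$ radii on
which $\Re\epsilon^q=0$.
\end{conjecture}

\appendix

\section{The inverse of the period function.}

We prove Lemma~\ref{lem:inverse}. The function $\psi$ has no zeros in the unit
disc. With $y=Q^2$,
\[
\frac{QF'(Q)}{F(Q)}=\frac{1+9y+25y^3+49y^6+\cdots}{\psi(y)} .
\]
On $|y|=\frac13$ the term $9y$ has modulus $3$, and the moduli of the other
terms of the numerator add up to less than $2.1$. By Rouch\'e's theorem, the
numerator has exactly one zero in $|y|\leq\frac13$. This zero is simple, real
and negative, so it is $-\Lambda$. Since
$F(it)=16\pi^2it\,\psi(-t^2)^4$, the claims on $Q_*$ follow.

As $F$ is odd, it remains to continue the inverse to the right half--plane. The
germ will then continue along every ray of the doubly slit plane, and so define
a holomorphic function there.

Put $Q=e^{-v}$, so that $v=\pi^2/\zeta$. Let $v_0=\frac12\ln3$ and
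\[
\Omega=\{\Re v>v_0,\ |\Im v|<\tfrac\pi2\}
\cup\{0<\Re v\leq v_0,\ |\arg v|<\tfrac\pi3\}.
\]
We take the branch of $\ln F$ on $\Re v>0$ which is real for real $v$.

\emph{There are no critical points in $\Omega$.} For the half--strip this was
just shown. In the triangle, $a=\Re\zeta\geq\pi^2/(4v_0)>4$ and $|\zeta|\leq2a$.
By \eqref{eq:poisson},
\[
\frac{d\sqrt F}{d\zeta}
=\vartheta\Big(1+2\sum_{n\geq1}(-1)^n(1-2n^2\zeta)e^{-n^2\zeta}\Big).
\]
Here $|\vartheta-1|<0.04$ and $2\sum_{n\geq1}(1+4n^2a)e^{-n^2a}<0.7$. So the
derivative does not vanish.

\emph{On $\partial\Omega\setminus\{0\}$ we have $|\Im\ln F|\geq\pi/2$.} On the
horizontal sides $y$ is negative and $\psi(y)>0$, so equality holds. On the
oblique sides $|\Im\ln F|\geq\frac{2\pi}3-4\arcsin0.04>\frac\pi2$. On the lower
vertical side write $v=v_0-\frac i2(\pi-\phi)$, with
$0\leq\phi\leq\pi-\sqrt3\ln3<1.24$. Then $y=\frac13e^{i(\pi-\phi)}$. Using
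$|\sin j\phi|\leq j\sin\phi$, we get
\[
\Im\psi(y)\geq\Big(\frac13-\frac3{3^3}-\frac6{3^6}-\cdots\Big)\sin\phi
\geq0.21\sin\phi,\qquad
|\psi(y)|\leq|1+y|+0.04\leq1.1 .
\]
Hence $\arg\psi(y)\geq0.19\sin\phi\geq0.19\,\phi\,(1-\phi^2/6)\geq\phi/8$, and
\[
\Im\ln F=\tfrac12(\pi-\phi)+4\arg\psi(y)\geq\tfrac\pi2 .
\]
The upper vertical side follows by conjugation.

Finally $F\to0$ as $v\to\infty$ in $\Omega$, and $F\to\infty$ as $v\to0$ in
$\Omega$. So $\ln F$ is a proper local biholomorphism from
$\{v\in\Omega:|\Im\ln F|<\pi/2\}$ to the strip $|\Im\ln F|<\pi/2$. It is
therefore a covering. The strip is simply connected, so the component containing
the positive real axis is mapped onto it bijectively. This gives an inverse on
the right half--plane. It agrees with the germ at $0$ on the positive axis, and
hence continues it. \qed

\begin{thebibliography}{99}

\bibitem{BFG} A.~Berretti, C.~Falcolini and G.~Gentile:
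\emph{Shape of analyticity domains of Lindstedt series: the standard map},
Phys. Rev. E \textbf{64} (2001), 015202.

\bibitem{BG1} A.~Berretti and G.~Gentile:
\emph{Scaling properties for the radius of convergence of a Lindstedt series:
the standard map}, J. Math. Pures Appl. \textbf{78} (1999), 159--176.

\bibitem{BG2} A.~Berretti and G.~Gentile:
\emph{Bryuno function and the standard map},
Comm. Math. Phys. \textbf{220} (2001), 623--656.

\bibitem{BG3} A.~Berretti and G.~Gentile:
\emph{Scaling of the critical function for the standard map: some numerical
results}, Nonlinearity \textbf{17} (2004), 649--670.

\bibitem{BM} A.~Berretti and S.~Marmi:
\emph{Scaling near resonances and complex rotation numbers for the standard
map}, Nonlinearity \textbf{7} (1994), 603--621.

\bibitem{CL} T.~Carletti and J.~Laskar:
\emph{Scaling law in the standard map critical function. Interpolating
Hamiltonian and frequency map analysis},
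Nonlinearity \textbf{13} (2000), 2033--2061.

\bibitem{Chirikov} B.~V.~Chirikov:
\emph{A universal instability of many--dimensional oscillator systems},
Phys. Rep. \textbf{52} (1979), 263--379.

\bibitem{Davie} A.~M.~Davie:
\emph{The critical function for the semistandard map},
Nonlinearity \textbf{7} (1994), 219--229.

\bibitem{Gelfreich} V.~G.~Gelfreich:
\emph{A proof of the exponentially small transversality of the separatrices for
the standard map}, Comm. Math. Phys. \textbf{201} (1999), 155--216.

\bibitem{Herman} M.~R.~Herman:
\emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau},
vol.~1, Ast\'erisque \textbf{103--104} (1983).

\bibitem{Lazutkin} V.~F.~Lazutkin:
\emph{On the width of the instability zone near the separatrices of a standard
mapping}, Soviet Math. Dokl. \textbf{42} (1991), no.~1.

\bibitem{LM} M.~Levi and J.~Moser:
\emph{A Lagrangian proof of the invariant curve theorem for twist mappings},
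Proc. Sympos. Pure Math. \textbf{69} (2001), 733--746.

\bibitem{LT} R.~de la Llave and S.~Tompaidis:
\emph{On the singularity structure of invariant curves of symplectic mappings},
Chaos \textbf{5} (1995), 227--237.

\bibitem{Suris} Yu.~B.~Suris:
\emph{On the complex separatrices of some standard--like maps},
Nonlinearity \textbf{7} (1994), 1225--1236.

\bibitem{Treschev} D.~Treschev:
\emph{Width of stochastic layers in near--integrable two--dimensional symplectic
maps}, Physica D \textbf{116} (1998), 21--43.

\bibitem{TZ} D.~Treschev and O.~Zubelevich:
\emph{Invariant tori in Hamiltonian systems with two degrees of freedom in a
neighborhood of a resonance},
Regul. Chaotic Dyn. \textbf{3} (1998), no.~3, 73--81.

\bibitem{Ushiki} S.~Ushiki:
\emph{Sur les liaisons--cols des syst\`emes dynamiques analytiques},
C. R. Acad. Sci. Paris S\'er. A \textbf{291} (1980), 447--449.

\bibitem{WW} E.~T.~Whittaker and G.~N.~Watson:
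\emph{A course of modern analysis}, 4th edition, Cambridge Univ. Press (1927).

\end{thebibliography}

\end{document}
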